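# Wigner Ergodicity of Every Eigenstate in Weakly Rough Billiards

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a disk with weak Gaussian boundary roughness it is proved that every Dirichlet eigenfunction in an octave of wave numbers fills the energy surface with an explicit Breit–Wigner weight. The eigenfunctions are then uniform in phase space, although they occupy a vanishing fraction of the modes on that surface. The result holds in an open range of scaling exponents, with no average over states or boundaries and no random-phase assumption.

---

Shnirelman's theorem and its versions for billiards [1] say that classical ergodicity makes most eigenfunctions uniform at high energy. They do not describe how this limit is reached. Frahm and Shepelyansky studied that question for a disk with a slightly rough wall [2,3]. Between the localized and the fully ergodic regimes they predicted a third one, which they named *Wigner ergodicity* [3]. There an eigenstate reaches all parts of the energy surface but contains only the few disk modes within a Breit–Wigner width of its energy. Their argument replaces the billiard by a band matrix, treats the scattering phases as random, and yields an averaged local density of states. They left open whether the arithmetic of the disk spectrum matters.

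The regime was later seen in microwave cavities [4], but we know of no proof that it exists. For matrices with independent entries, the ideas of Wigner and Deutsch [5] have become theorems on Breit–Wigner profiles [6], eigenstate thermalization [7] and band matrices [8]. Quantum unique ergodicity is also known for certain nonlocal perturbations of the Laplacian [9]. None of these results covers a rough wall, where the coupling is a Toeplitz matrix with few random parameters and the diagonal is fixed by Bessel functions.

Here we prove Wigner ergodicity for the Dirichlet Laplacian itself, in part of the predicted range. The statement is stronger than the one proposed in [3], since it holds for each eigenfunction and for arbitrary bounded observables.

The billiard is $\Omega=\{r<1+h(\theta)\}$, with
$$h(\theta)=\frac{\sqrt\Gamma}{K\sqrt{M-1}}\sum_{m=2}^M(\xi_m\cos m\theta+\xi_{-m}\sin m\theta),\qquad \beta:=\frac MK\le1. \tag{1}$$
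The $\xi_m$ are independent standard Gaussians and $K$ is large. Let $\psi_\alpha$ be a normalized Dirichlet eigenfunction with eigenvalue $k_\alpha^2$, extended by zero. The modes of the unit disk $\mathbb D$ are $\phi_{nl}=J_l(k_{nl}r)e^{il\theta}/[\sqrt\pi J_l'(k_{nl})]$. We put $C_{nl}=\langle\phi_{nl},\psi_\alpha\rangle$, with inner products taken over $\mathbb D$.

For $k\in[K,2K]$ let $\epsilon^2=k^2\,\mathbb Eh^2=\Gamma k^2/K^2$ and $c_l=\sqrt{1-l^2/k^2}$. Put $\mathfrak m_l=ic_l$ for $|l|\le k$ and $\mathfrak m_l=\sqrt{l^2/k^2-1}$ otherwise. With $\operatorname{avg}_m$ the mean over $2\le|m|\le M$, define
$$\Sigma_l=\epsilon^2\operatorname{avg}_m\mathfrak m_{l+m},\qquad \gamma_l=\operatorname{Im}\Sigma_l,\qquad p_{nl}(k)=\frac{2}{\pi k}\,\frac{\gamma_l}{|k-k_{nl}-\Sigma_l|^2}. \tag{2}$$
Fix $\tau>0$. An event has *overwhelming probability* if its complement has probability $O(K^{-D})$ for every $D$.

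**Theorem 1.** *Suppose that*
$$\Theta:=\Gamma+K^{-1/3}/\Gamma\le K^{-\tau}\beta^{17}. \tag{3}$$
*Let $A(k)$ be nonrandom Hermitian operators on $L^2(\mathbb D)$, possibly depending on $K$, with $\|A(k)\|\le1$ and $\|A(k)-A(k')\|\le K^2|k-k'|$. With overwhelming probability, all eigenfunctions with $k_\alpha\in[K,2K]$ satisfy*
$$\Big|\langle\psi_\alpha,A(k_\alpha)\psi_\alpha\rangle-\sum_{n,l}p_{nl}(k_\alpha)\,\langle\phi_{nl},A(k_\alpha)\phi_{nl}\rangle\Big|\le K^{-\tau/17}. \tag{4}$$

The line shape alone holds for much narrower roughness bands.

**Theorem 2.** *Suppose that $\Gamma\le K^{-\tau}$, $\Gamma M\ge K^{2/3+\tau}$ and $\beta\le K^{-\tau}$. Fix real $\chi\in C_c^1(-1,1)$ and $\varphi\in C^1_c(\mathbb R)$. With overwhelming probability, all eigenfunctions with $k=k_\alpha\in[K,2K]$ satisfy*
$$\Big|\sum_{n,l}|C_{nl}|^2\chi(l/k)\Big[\varphi\Big(\frac{k-k_{nl}}{\epsilon^2c_l}\Big)-\int\frac{\varphi(y)\,dy}{\pi(1+y^2)}\Big]\Big|\le K^{-\tau/21}. \tag{5}$$

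For $\Gamma=K^{-a}$ and $M=K^{1-b}$, Theorem 1 covers $0\le17b<\min(a,\tfrac13-a)$. Theorem 2 covers $a,b>0$ with $a+b<\tfrac13$.

The proof first maps the billiard onto a band matrix with a controlled error, and shows that the diagonal is sufficiently equidistributed. It then establishes ergodicity for all approximate null vectors of a free-probability version of that matrix, and transfers this back to the Gaussian one.

We write $x\lesssim y$ for $x\le Cy$, and $x\prec y$ or $x=O_\prec(y)$ when a fixed power of $\log K$ is also allowed. Under either theorem, $\Gamma\le K^{-\tau}$ and $\Gamma M\ge K^{2/3+\tau}$. From now on $k$ belongs to a grid of $O(K^{11})$ points, of mesh $K^{-10}$, which avoids the zeros of all $J_l'$, and $|k_\alpha-k|\le K^{-10}$. By a union bound it suffices to treat one $k$. Replacing $k_\alpha$ by $k$ in (4) and (5) costs $O(K^{-1})$.

On $\Lambda=\{|l|\le3k\}$ define the diagonal matrices
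$$H_l=\frac{J_l(k)}{J_l'(k)},\quad G_l=\frac1{H_l-\Sigma_l},\quad Y_l=\operatorname{Im}G_l=\gamma_l|G_l|^2,\quad R_l^2=\frac{w}{|H_l|+w},$$
where $w=\Gamma\log^4K$. The letter $V$ denotes both the function $kh$ and its Toeplitz matrix on $\Lambda$. Thus $H+V$ is a version of the band matrix of [3].

We use the following standard facts [10]. For fixed $l$, the zeros $k_{nl}$ are more than 3 apart and exceed $|l|+2.4$. For $|l|>k$ one has $H_l\ge k/|l|$. The Debye approximation gives, uniformly,
$$\begin{aligned}H_l&=c_l^{-1}\tan\tilde\mu_l,\quad \tilde\mu_l=\mu(l)+O(k^{-1}c_l^{-3}),&&|l|\le k-k^{2/3},\\ 1/H_l&=\mathfrak m_l+O(k^{-2/3}),&&k+k^{2/3}\le|l|\le4k,\end{aligned} \tag{6}$$
where $\mu(t)=kc_t-t\arccos(t/k)+\pi/4$, so that $\mu''(t)=1/(kc_t)$.

For $|l|\le k$ we also have
$$|\Sigma_l|\asymp\gamma_l\asymp\Gamma(c_l^2+\beta)^{1/2}. \tag{7}$$
The upper bound follows from $|\mathfrak m_{l+m}|^2\le c_l^2+3\beta$. The lower bound comes from the shifts $M/4\le|m|\le M/2$ directed towards $l=0$. In particular, $\gamma_l$ changes by a bounded factor over distances $O(M)$.

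Call a mode *resonant* if $|k_{nl}-k|\le\epsilon^{1/2}$. Each $l$ has at most one such mode. Let $\mathcal R\subset(-k,k)$ be the set of $l$ that have one, and put $Ef=\sum_{l\in\mathcal R}f_l\phi_{n(l),l}$. Gaussian tail bounds and Bernstein's inequality give $k\|h\|_\infty+\|h'\|_\infty\prec\epsilon$ with overwhelming probability. We work on this event.

**Lemma 1.** *For each $\psi_\alpha$ there is $f\in\ell^2(\Lambda)$ with*
$$\|f\|\lesssim1,\qquad\|R(H+V)f\|\prec\epsilon^3,\qquad\|\psi_\alpha-Ef\|_{L^2(\mathbb R^2)}\prec\epsilon^{1/2}.$$

*Proof.* On the wall set $F\,d\theta=(\sqrt2k_\alpha)^{-1}\partial_n\psi_\alpha\,ds$. Write $[u]_l=(2\pi)^{-1/2}\int ue^{-il\theta}d\theta$ and $F_l=[F]_l$. Rellich's identity $\int(x\cdot n)|\partial_n\psi_\alpha|^2ds=2k_\alpha^2$ gives $\|F\|\lesssim1$. Green's formula gives the exact null-field equations [11]
$$[F\,J_l(k+W)]_l=0,\qquad W=k_\alpha(1+h)-k=V+O(K^{-10}). \tag{8}$$
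For $|l|\le4k$, Bessel's equation has bounded coefficients in a complex disk of radius 2 about $k$. Hence
$$J_l(k+t)=J_l(k)\Big(1+\sum_{j\ge2}a_{lj}t^j\Big)+J_l'(k)\Big(t-\frac{t^2}{2k}+\sum_{j\ge3}b_{lj}t^j\Big)$$
with bounded $a_{lj},b_{lj}$. Since $\|W^jF\|\le\|W\|_\infty^j\|F\|$, equation (8) becomes
$$H_l(F_l+e_l)+[VF]_l+e'_l=0,\qquad\|e\|\prec\epsilon^2,\quad\|e'\|\prec\epsilon^3.$$
On $k<|l|\le4k$ we have $H_l\ge1/4$, so this part of $F$ has norm $\prec\epsilon$. Let $f$ be $F+e$ restricted to $\Lambda$. Then $(H+V)f$ is $O_\prec(\epsilon^3)$ plus a truncation error of norm $\prec\epsilon^2$. That error is supported in $|l|>2k$, where $R_l\prec\epsilon$. This proves the first two bounds.

For the third, consider the modes with $k_{nl}\le2k$. The functions $b_{nl}(t)=J_l(k_{nl}+t)/J_l'(k_{nl})$ are uniformly bounded for complex $|t|\le2$, with $b_{nl}(0)=0$ and $b_{nl}'(0)=1$. Continue $\phi_{nl}$ analytically and put $D_{nl}=\int_\Omega\bar\phi_{nl}\psi_\alpha$. On $1<r<1+\|h\|_\infty$ each mode has squared norm $\prec\epsilon^3/k$, and there are $O(k)$ modes for each $l$. Cauchy–Schwarz in each angular sector gives $\sum|D_{nl}-C_{nl}|^2\prec\epsilon^3$.

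By Green's formula,
$$(k_{nl}^2-k_\alpha^2)D_{nl}=2k_\alpha[F\,b_{nl}(k_{nl}h)]_l. \tag{9}$$
Let $U_l=\sum_{j\ge1}|[V^jF]_l|$, so that $\|U\|\prec\epsilon$. Then $|D_{nl}|\lesssim U_l/|k_{nl}-k_\alpha|$. The nonresonant modes with $k_{nl}\le2k$ therefore have total weight $\prec\epsilon$.

For a resonant mode put $y=k_\alpha-k_{nl}$ and subtract from (9) the corresponding multiple of (8). This gives, by continuity also for $y=0$,
$$D_{nl}=\frac{2k_\alpha}{k_\alpha+k_{nl}}\Big[F(1+h)\int_0^1b_{nl}'\big(k_{nl}h+sy(1+h)\big)ds\Big]_l=F_l+O(\epsilon^{1/2}|F_l|+U_l).$$

It remains to exclude $k_{nl}>2k$. Shrink $\psi_\alpha$ unitarily by the factor $1+\|h\|_\infty$. The result lies in $H_0^1(\mathbb D)$ and differs from $\psi_\alpha$ by $O_\prec(\epsilon)$ in $L^2$. Its coefficients obey $\sum(k_{nl}^2-k_\alpha^2)|\tilde C_{nl}|^2=O(k^2\|h\|_\infty)$. The terms with $k_{nl}\le2k$ contribute $O_\prec(\epsilon k^2)$, so the remaining modes have weight $\prec\epsilon$. ∎

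We next replace the random-phase assumption by estimates. Put $\nu=\beta^{1/2}$ under Theorem 1. Under Theorem 2 put $\nu=1$, and assert all estimates involving $G$ or $\nu$ only on $|l|\le x_0k$, for any fixed $x_0<1$. In both cases $\gamma_l\gtrsim\nu\Gamma\ge K^{-1/3}$ at the relevant sites with $|l|\le k$, and
$$|G_l|\lesssim\frac1{|H_l|+\nu\Gamma}\le\frac{R_l^2}{\nu\Gamma}. \tag{10}$$
Set $\zeta=\Gamma+K^{2/3}/(\nu\Gamma M)$. Then $\zeta/\nu\le K^{-\tau}\beta^{15}$ in the first case and $\zeta\le2K^{-\tau}$ in the second.

**Lemma 2.** *For intervals $I,I+d\subset\Lambda$ with $d\ne0$, and for $s>0$,*
$$\#\{l\in I:|H_l|\le s\}\lesssim s|I|+k^{2/3},\qquad\sum_IR_l^2\lesssim w|I|\log K+k^{2/3}, \tag{11}$$
$$\sum_IR_l^2R_{l+d}^2\prec\Gamma^2\big(|I|+k/|d|\big)+k^{2/3}. \tag{12}$$
*If $|I|\lesssim M$, then also*
$$\sum_I|G_l|\prec M,\qquad\Big|\sum_I(G_l-\mathfrak m_l)\Big|+\Big|\sum_I\gamma_lG_l^2\Big|\prec M\zeta. \tag{13}$$

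*Proof.* We use two classical bounds [12] for $S=\sum_Ie^{2\pi i\vartheta(l)}$. If $|\vartheta''|\asymp\lambda$, then $|S|\lesssim|I|\lambda^{1/2}+\lambda^{-1/2}$. If $\vartheta'$ is monotone and $\lambda\le|\vartheta'|\le1/2$, then $|S|\lesssim1/\lambda$.

Call $l$ regular if $|l|\le k-k^{2/3}$. Let $I$ and $I+d$ be regular, and let $\pi\vartheta(t)=j\mu(t)+j'\mu(t+d)$ with integers $|j|,|j'|\le k^{1/3}$, not both zero. We claim that
$$|S|\lesssim k^{2/3}+\mathbf 1_{j+j'=0}\,k/|jd|. \tag{14}$$
By symmetry assume $|j|\le|j'|$. Since $\vartheta''$ is algebraic of bounded degree, $I$ splits into $O(1)$ pieces on which it is monotone and of one sign. Decompose the set $|\vartheta''|\ge k^{-4/3}$ dyadically. It contributes $O(k^{2/3}+\int|\vartheta''|^{1/2})=O(k^{2/3})$, because $\int|\vartheta''|\le|j|+|j'|$.

On the remaining set $|ju+j'|\le\pi k^{-1/3}$, where $u(t)=c_{t+d}/c_t$. This set is empty if $j=0$, so a single phase $j'\mu/\pi$ gives $O(k^{2/3})$ on any regular interval. Direct differentiation shows that $-k(\log c_t)''\ge\max\{|(\log c_t)'|,\mu''(t)\}$. Integrating between $t$ and $t+d$, we see that $u$ is monotone and
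$$k|u'|\ge u\max\{|\log u|,\ |\mu'(t+d)-\mu'(t)|\}.$$
If $j+j'\ne0$, then on the remaining set $k|ju'|\ge|j|(u-1)\ge1/2$. If $j+j'=0$, then $k|ju'|\ge1/2$ on its part where $|\vartheta'|\ge1/2$. These sets therefore have length $O(k^{2/3})$. Where $j+j'=0$ and $|\vartheta'|<1/2$, use $|\vartheta'|\ge|jd|/(\pi k)$ and the second classical bound. This proves (14).

Let $s\ge k^{-1/3}$. At a regular site, $|H_l|\le s$ forces $\mu(l)/\pi$ to lie within $O(s)$ of an integer. That condition has a Fejér majorant of degree at most $1/s$ with coefficients $O(s)$. There are $O(k^{2/3})$ other sites with $|H_l|<1/4$. We obtain the count in (11) and, for $s,s'\ge k^{-1/3}$,
$$\#\{l\in I:|H_l|\le s,\ |H_{l+d}|\le s'\}\lesssim ss'\big(|I|+k\log k/|d|\big)+k^{2/3}.$$
Dyadic summation and (10) give the rest of (11), then (12) and the first bound in (13).

For the sum of $G_l-\mathfrak m_l$, the sites within $k^{2/3}$ of $\pm k$ contribute $O(k^{2/3}/\nu\Gamma)$. Those further out contribute $O(M\Gamma)$ by (6). At a regular site, regard $G_l$ as a function of the phase. Then $|\partial_\mu G_l|\lesssim(1+|G_l|)/(c_l\gamma_l)$. Since $kc_l^4\ge k^{1/3}$, Gronwall's inequality shows that replacing $\tilde\mu_l$ by $\mu(l)$ costs $O\big((1+|G_l|)k^{-1/3}/\gamma_l\big)$. These errors sum to $O_\prec(M\zeta)$.

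After this replacement, with $\omega=-ic_l\Sigma_l$ and $\varkappa=(1-\omega)/(1+\omega)$,
$$G_l=\frac{ic_l}{1+\omega}\Big(1+(1+\varkappa)\sum_{j\ge1}\varkappa^{j-1}e^{-2ij\mu(l)}\Big).$$
The constant term is $\mathfrak m_l+O(\Gamma)$. Consider a dyadic piece on which $c_l\asymp c$ and $\gamma_l\asymp\gamma$. Its length is $O(kc^2)$. There $\operatorname{Re}\omega\asymp|\omega|\asymp c\gamma$, and $\omega$ has variation $O(c\gamma)$ because $\mathfrak m$ is piecewise monotone. The $j$th coefficient thus has supremum and variation $O(ce^{-jc\gamma/C})$. Summation by parts bounds the oscillating terms by a constant times
$$c\sum_{j\ge1}e^{-jc\gamma/C}\big[(jkc^3)^{1/2}+(kc/j)^{1/2}\big]\lesssim c\,k^{1/2}\gamma^{-3/2}\lesssim c\,M\zeta.$$
Now sum over dyadic $c$. The argument is unchanged if $\Sigma_l$ is replaced by $\Sigma_l+z\gamma_l$ with complex $|z|\le1/2$. Cauchy's estimate at $z=0$ then bounds $\sum\gamma_lG_l^2$. ∎

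We now pass to free probability. Let $a_m$ be the creation operators on the full Fock space, so that $a_m^*a_{m'}=\delta_{mm'}$. For a Gaussian matrix $X=X_0+\sum\xi_mX_m$, let $X_{\rm fr}$ be the result of replacing $\xi_m$ by $a_m+a_m^*$. Then $V_{\rm fr}=L+L^*$ with $L=\sum V_m\otimes a_m$. For a matrix $B$ on $\Lambda$, extended by zero,
$$L^*BL=\mathcal S(B),\qquad\mathcal S(B)_{ll'}=\epsilon^2\operatorname{avg}_mB_{l+m,l'+m}. \tag{15}$$
Put $Z=R(H+V)R/\Gamma$. Let $\Pi$ project on $|l|\le k$, and on its range put $\hat\gamma=\mathcal S(\Pi Y)$. Lemma 2 and (7) give
$$\|\mathcal S(R^2)\|\lesssim\Gamma w\log K,\qquad\|\Pi(\mathcal S(G)-\Sigma)\|\prec\Gamma\zeta,\qquad\|\hat\gamma/\gamma-1\|\prec\zeta/\nu, \tag{16}$$
$$\sum_{l'\in I}Y_{l'}\asymp M\gamma_l/\Gamma\qquad\text{if } l\in I\subset[-k,k],\ |I|\asymp M. \tag{17}$$
Write $G_+=G$, $G_-=\bar G$, and likewise $\Sigma_\pm$. For signs $s,s'$ define, on the range of $\Pi$,
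$$\Phi_{ss'}(B)=\hat\gamma^{-1/2}\,\mathcal S\big(G_s\gamma^{1/2}B\gamma^{1/2}\bar G_{s'}\big)\,\hat\gamma^{-1/2}.$$
The next lemma splits an approximate null vector into incoming and outgoing waves, each nearly fixed by an isometry. The splitting is analogous to the non-backtracking method of Anantharaman and Sabri for graphs [13].

**Lemma 3.** *Let $\hat A=\Pi\hat A\Pi$ with $\|\hat A\|\le1$, and let $B=\Gamma\gamma^{-1/2}\hat A\gamma^{-1/2}$. For every unit vector $g$ of the free model and every $j\ge1$,*
$$|\langle g,R\hat ARg\rangle|\prec\nu^{-2}j^{1/2}\big(\|Z_{\rm fr}g\|+\epsilon+\zeta/\nu\big)^{1/2}+\nu^{-1}\max_{s,s'}\|\Phi_{ss'}^j(B)\|. \tag{18}$$
*The maps $\Phi_{ss'}$ are contractions. For $s\ne s'$ and diagonal $b$, one has $\|\Phi^2_{ss'}(b)\|\prec(\zeta/\nu)\|b\|$.*

Under Theorem 2 we take $j=2$ and require $g,\hat A,b$ to be supported in $|l|\le x_0k$. Only sites within $O(M)=o(k)$ of that range then enter the proof.

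*Proof.* Put $f=Rg$, $r=(H+L+L^*)f$ and $u_s=(\Sigma_s+L^*)f$. By (15) and (16), $\|u_s\|\prec\Gamma$. Apply $L^*G_s$ to the identity $r=G_s^{-1}f+Lf+u_s$. This gives
$$u_s+L^*\Pi G_su_s=L^*G_sr-L^*(1-\Pi)G_su_s+(\Sigma_s-\mathcal S(G_s))f. \tag{19}$$
Define
$$q_s=(\Gamma\gamma)^{-1/2}\Pi u_s,\qquad T_s=-\gamma^{1/2}\bar G_s\,\Pi L\Pi\,\hat\gamma^{-1/2}.$$
Then $\|q_s\|\prec\nu^{-1/2}$. By (15), $T_s^*T_s=\Pi$ and $T_s^*BT_{s'}=\Phi_{ss'}(B)$, which proves the contraction property.

Multiply (19) by $(\Gamma\gamma)^{-1/2}\Pi$. The left side becomes $q_s-(\hat\gamma/\gamma)^{1/2}T_s^*q_s$. On the right, $r=\Gamma R^{-1}Z_{\rm fr}g$ and $|G|^2R^{-2}\lesssim\Pi Y/(\nu\Gamma)+|G|/\Gamma$. By (13) and (16),
$$\|\gamma^{-1/2}\Pi L^*G_sR^{-1}\|^2=\max_{|l|\le k}\frac{\mathcal S(|G|^2R^{-2})_l}{\gamma_l}\prec\frac1{\nu\Gamma}.$$
The first term on the right is therefore $O_\prec(\nu^{-1/2}\|Z_{\rm fr}g\|)$. The second is $O_\prec(\nu^{-1/2}\epsilon)$, since $\|L\|\le\epsilon$ and $\|(1-\Pi)G\|\lesssim1$. The third is $O_\prec(\nu^{-1/2}\zeta)$. With $z=\|Z_{\rm fr}g\|+\epsilon+\zeta/\nu$, we conclude that $\|q_s-T_s^*q_s\|\prec\nu^{-1/2}z$. As $T_s$ is an isometry,
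$$\|q_s-T_s^jq_s\|^2=2\operatorname{Re}\langle q_s-T_s^{*j}q_s,q_s\rangle\prec jz/\nu.$$
On the other hand $u_+-u_-=2i\gamma f$, so
$$\langle f,\hat Af\rangle=\tfrac14\sum_{s,s'}ss'\langle q_s,Bq_{s'}\rangle.$$
Replacing each $q_s$ by $T_s^jq_s$ and using $\|B\|\lesssim1/\nu$ gives (18).

For diagonal $b$ we have $\Phi_{+-}(b)=\mathcal S(\Pi\gamma G^2b)/\hat\gamma$. Numerator and denominator are moving sums. By (17), their variations over a length $O(M)$ near $l$ are $O(\gamma_l\|b\|)$ and $O(\gamma_l)$. Hence $\Phi_{+-}(b)$ has variation $O(\|b\|)$ there. Summation by parts against the last sum in (13) gives the bound on $\Phi_{+-}^2(b)$. The case $\Phi_{-+}$ is its conjugate. ∎

To return to Gaussian matrices we use the intrinsic freeness theorem of Bandeira, Boedihardjo and van Handel [14]. For Hermitian $X=X_0+\sum\xi_mX_m$ of dimension $d$, let $\sigma^2=\|\sum X_m^2\|$, and let $v^2$ be the norm of the covariance matrix of the entries. For $t\ge0$, with probability at least $1-e^{-t^2}$,
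$$\operatorname{sp}X\subset\operatorname{sp}X_{\rm fr}+C(\sigma v)^{1/2}\big(\log^{3/4}d+t\big)[-1,1]. \tag{20}$$
We also use $\|X_{\rm fr}-X_0\|\le2\sigma$ and $\mathbb P(\|X-X_0\|\ge t\sigma)\le2de^{-t^2/2}$ [15]. For a non-Hermitian matrix, $\sigma$ and $v$ refer to its Hermitian dilation.

**Lemma 4.** *Let $X$ be a rectangular Gaussian matrix with $O(K)$ rows and columns, and put $\Delta=C(\sigma v)^{1/2}\log K$ with $C$ large. Let $Q$ be nonrandom and Hermitian with $\|Q\|\le1$, and let $\delta\ge0$, $\eta>\Delta$. If $Q\le\delta+\eta^{-2}X_{\rm fr}^*X_{\rm fr}$, then with overwhelming probability*
$$Q\le\delta+3\Delta/\eta+\eta^{-2}X^*X.$$

*Proof.* Set
$$N=\begin{pmatrix}X\\ \eta(1+\delta-Q)^{1/2}\end{pmatrix},\qquad\tilde X=\begin{pmatrix}\eta&N^*\\N&-\eta\end{pmatrix}.$$
A number $\lambda>-\eta$ lies in $\operatorname{sp}\tilde X$ exactly when $\lambda^2-\eta^2\in\operatorname{sp}N^*N$, and the same holds in the free model. The hypothesis says $N_{\rm fr}^*N_{\rm fr}\ge\eta^2$, so $\tilde X_{\rm fr}$ has no spectrum in $(-\eta,\sqrt2\eta)$. By (20), the eigenvalue $(\eta^2+\min\operatorname{sp}N^*N)^{1/2}$ of $\tilde X$ is at least $\sqrt2\eta-\Delta$. Hence $N^*N\ge\eta^2-3\eta\Delta$, which is the claim. ∎

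These inequalities will be applied to $g=R^{-1}f$, with $f$ from Lemma 1. By (16) and the tail bound, $\|RVR\|\le w/4$ with overwhelming probability. Since $|H|R^2=w(1-R^2)$, we get $w(\|g\|-\|f\|)\le\Gamma\|Zg\|+w\|g\|/4$. Therefore
$$\|g\|\lesssim1,\qquad\|Zg\|\prec\epsilon. \tag{21}$$
Moreover $\sigma(Z)\prec1$ by (16). Different harmonics occupy different diagonals, so (12) gives
$$v(Z)^2\lesssim\frac1{\Gamma M}\max_m\sum_lR_l^2R_{l+m}^2\prec\Theta/\beta. \tag{22}$$

*Proof of Theorem 1.* Let $\bar A$ be the average of $\langle\phi_{nl},A(k)\phi_{nl}\rangle$ over the resonant modes, with weights $Y_l\hat\gamma_l/\gamma_l$. Apply Lemma 3 with $\hat A=\frac12E^*(A(k)-\bar A)E$ and $j=\lceil\beta^{-2}\log^2K\rceil$.

Each $\Phi_{ss'}$ acts separately on the diagonals of $B$. By (10) and (12), it multiplies the supremum of any diagonal other than the main one by $O_\prec(\Theta/\beta\nu^3)=O_\prec(K^{-\tau})$. After $j$ steps these entries are smaller than any power of $K$.

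On the main diagonal, $\Phi_{++}$ and $\Phi_{--}$ equal the Markov operator $Pb=\mathcal S(\Pi Yb)/\hat\gamma$. It is reversible for the probability $\pi_l\propto Y_l\hat\gamma_l$. The choice of $\bar A$ makes $\sum\pi_lB_{ll}=0$.

To bound the spectral gap, cut $[-k,k]$ into $O(1/\beta)$ blocks $I_i$ of lengths between $M/20$ and $M/10$. Let $l\in I_i$, and let $l'$ lie in the same or an adjacent block. Summing over a block two or three places away from both, (17) gives $P^2(l,l')\gtrsim\pi_{l'}/\pi(I_i)$. With $\bar b_i$ the block means,
$$\mathcal D(b):=\|b\|_\pi^2-\|Pb\|_\pi^2\gtrsim\sum_i\pi(I_i)\big(\operatorname{Var}_{I_i}b+|\bar b_i-\bar b_{i+1}|^2\big).$$
By (7) and (17), $\pi(I_i)$ decreases, up to a constant factor, away from the central block $i_0$. Cauchy–Schwarz along the path to $i_0$ gives $\pi(I_i)|\bar b_i-\bar b_{i_0}|^2\lesssim\mathcal D(b)/\beta$. Summing over $i$ yields $\operatorname{Var}_\pi b\lesssim\beta^{-2}\mathcal D(b)$. Since also $P(l,l')\lesssim\beta^{-2}\pi_{l'}$, the main diagonal of $\Phi_{ss}^j(B)$ is uniformly smaller than any power of $K$.

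The mixed signs are covered by Lemma 3. For every unit vector $g$ of the free model, (18) now gives
$$|\langle g,R\hat ARg\rangle|\prec\beta^{-2}\big(\|Z_{\rm fr}g\|+K^{-\tau/2}\beta^8\big)^{1/2}.$$
Put $\eta=K^{-\tau/8}\beta^4$. Treating $\|Z_{\rm fr}g\|\le\eta$ and $\|Z_{\rm fr}g\|>\eta$ separately, we obtain
$$\pm R\hat AR\le\delta+\eta^{-2}Z_{\rm fr}^2,\qquad\delta\prec K^{-\tau/16}.$$
By (3) and (22), $\Delta\prec K^{-\tau/4}\beta^4$. Lemma 4 and (21) give $|\langle f,\hat Af\rangle|\prec K^{-\tau/16}$, simultaneously for all eigenfunctions near $k$. By Lemma 1, $\langle\psi_\alpha,A(k)\psi_\alpha\rangle=\bar A+O_\prec(K^{-\tau/16})$.

It remains to identify $\bar A$. By (13), $\sum_{|l|\le k}Y_l=\pi k/2+O_\prec(k\zeta)$. If $|H_l|\le\epsilon^{1/2}/2$, the expansion after (8) shows that $J_l$ changes sign within $\epsilon^{1/2}$ of $k$. Thus $Y_l\lesssim\epsilon$ outside $\mathcal R$. On $\mathcal R$ we have $H_l=(k-k_{nl})(1+O(\epsilon^{1/2}))$, so
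$$p_{nl}=\frac2{\pi k}Y_l\,\big(1+O(\epsilon^{1/2})\big). \tag{23}$$
The nonresonant $p_{nl}$ sum to $O(\epsilon)$. Together with (16), this proves (4). ∎

*Proof of Theorem 2.* Let $\varphi_0$ be $\varphi$ minus its Cauchy mean, and rescale so that $|\chi|,|\varphi_0|\le1$. Take the diagonal matrix
$$\hat A_l=\mathbf 1_{\mathcal R}(l)\,\chi(l/k)\,\varphi_0\big((k-k_{n(l),l})/\epsilon^2c_l\big).$$
On an interval $I$ of length $O(M)$ near its support, $\Sigma_l=i\epsilon^2c_l(1+O(\beta))$. We may freeze $c_l,\gamma_l,\chi$ at values $c,\gamma,\chi_0$. By the estimates leading to (23),
$$\sum_IY_l\hat A_l=\chi_0\sum_I\Psi(\tilde\mu_l)+O\big(M(\beta+\epsilon^{1/2})\big),\qquad\Psi(\mu)=\frac{\varphi_0(y)}{\gamma(1+y^2)},\quad y=\frac{\tan\mu}{c\gamma}.$$
Over a period, $\Psi$ has mean $O(\Gamma)$ and variation $O(1/\Gamma)$. By (14) and the Erdős–Turán inequality, the counting discrepancy of $\tilde\mu_l$ modulo $\pi$ is $O(k^{2/3}\log k)$. Koksma's inequality [12] then gives $\|\Phi_{ss}(B)\|\prec K^{-\tau/4}$.

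Let $Z'$ be $Z$ with the harmonics $|m|\le K/M$ removed. The removed part has $\sigma^2\lesssim K/(\Gamma M^2)\le K^{-1/3}$. Its norm is therefore $\prec K^{-1/6}$ in both models. The hypotheses force $\tau\le1/9$, so this is smaller than $K^{-\tau}$.

Choose a smooth partition $\sum_i\rho_i(l)^2=1$ at scale $MK^{\tau/5}$. Let $X$ consist of the columns of $Z'$ in one window that meets the support of $\hat A$. With $\eta=K^{-\tau/10}$, Lemma 3 gives on this window
$$\pm R\hat AR\le\delta+\eta^{-2}X_{\rm fr}^*X_{\rm fr},\qquad\delta\prec K^{-\tau/20}.$$
As in (22), the bound (12) gives $v(X)^2\prec K^{-4\tau/5}$. Lemma 4 thus applies in all these windows with $\Delta\prec K^{-\tau/5}$.

The commutator $[Z',\rho_i]$ is a centered Gaussian matrix with $\sigma\prec K^{-\tau/5}$. It involves only coordinates within $M$ of the $i$th window. For $g$ as in (21), it follows that $\sum_i\|Z'\rho_ig\|^2\prec K^{-2\tau/5}$. Apply the window inequalities to $\rho_ig$ and sum over $i$. Since $\hat A$ is diagonal, the result is $|\langle f,\hat Af\rangle|\prec K^{-\tau/20}$. Lemma 1 now gives (5). ∎

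Both features of Wigner ergodicity follow from (4). First take for $A$ a smooth cutoff in $(k-k_{nl})/\Gamma$. By (11) and (23), for fixed $t\ge1$ the modes with $|k_{nl}-k_\alpha|\le t\Gamma$ carry weight $1-O(1/t)-o(1)$. There are $O(t\Gamma K)$ of them, a vanishing fraction of the order $K$ modes in the shell $|k_{nl}-k_\alpha|\le1$.

Next take a function of $x=l/k$. By (13) and (23), the angular momentum of every eigenfunction has the limiting law $\frac2\pi\sqrt{1-x^2}\,dx$. This is the weight that Liouville measure gives to the invariant tori of the disk, and the disk modes become uniform on these tori. Applied to semiclassical observables in the interior, (4) therefore gives equidistribution in phase space with no exceptional states.

For $M\ll K$ and away from $|l|=k$, the full width in energy is $4k\gamma_l\simeq4k\epsilon^2c_l$, which is the width $\Gamma_E$ of [3]. Formula (2) also covers two cases that this expression does not. For whispering-gallery modes, $\gamma_l$ saturates at order $\Gamma\beta^{1/2}$ instead of vanishing. For $|l|+M>k$, coupling to evanescent waves raises the line by $\operatorname{Re}\Sigma_l$, which can be comparable to its width.

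In conclusion, under (3) every eigenfunction of the rough billiard in the octave is Wigner ergodic. The range includes cases where the level spacing $1/K$, the Thouless scale $\Gamma\beta^2$, the width $\Gamma$ and the bounce scale $1$ are all separated by powers of $K$. It also answers the arithmetic question of [3] in this range: the zeros $k_{nl}$ fix the positions of the peaks, but to leading order they affect neither the width nor the coarse distribution along the energy surface. We have not treated the rest of the predicted region $a+2b<1$, the crossover at $\Gamma\asymp1$, or the level statistics. The exponent 17 is not optimized, and the threshold $K^{-1/3}$ comes from the exponential-sum bound (14).

---

[1] A. I. Shnirelman, Usp. Mat. Nauk **29**(6), 181 (1974); P. Gérard and É. Leichtnam, Duke Math. J. **71**, 559 (1993); S. Zelditch and M. Zworski, Commun. Math. Phys. **175**, 673 (1996).

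[2] K. M. Frahm and D. L. Shepelyansky, Phys. Rev. Lett. **78**, 1440 (1997); K. M. Frahm, Phys. Rev. B **55**, R8626 (1997).

[3] K. M. Frahm and D. L. Shepelyansky, Phys. Rev. Lett. **79**, 1833 (1997).

[4] Y. Hlushchuk, L. Sirko, U. Kuhl, M. Barth and H.-J. Stöckmann, Phys. Rev. E **63**, 046208 (2001).

[5] E. P. Wigner, Ann. Math. **62**, 548 (1955); J. M. Deutsch, Phys. Rev. A **43**, 2046 (1991).

[6] L. Benigni, arXiv:1711.07103.

[7] G. Cipolloni, L. Erdős and D. Schröder, arXiv:2012.13215; L. Erdős, J. Henheik and V. Riabov, arXiv:2607.03546.

[8] H.-T. Yau and J. Yin, arXiv:2501.01718; P. Ghosal and G. Remy, arXiv:2611.15085.

[9] S. Chatterjee and J. Galkowski, arXiv:1603.00597.

[10] G. N. Watson, *A Treatise on the Theory of Bessel Functions* (Cambridge, 1944), Chs. 8 and 15. The uniform errors in (6) are the Liouville–Green bounds, applied in the logarithmic variable, of F. W. J. Olver, *Asymptotics and Special Functions* (Academic Press, 1974), Ch. 6.

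[11] P. C. Waterman, J. Acoust. Soc. Am. **45**, 1417 (1969).

[12] S. W. Graham and G. Kolesnik, *Van der Corput's Method of Exponential Sums* (Cambridge, 1991), Theorems 2.1 and 2.2; L. Kuipers and H. Niederreiter, *Uniform Distribution of Sequences* (Wiley, 1974), Ch. 2. Exponential sums were applied to the disk spectrum by N. V. Kuznetsov and B. V. Fedosov, Differ. Uravn. **1**, 1682 (1965).

[13] N. Anantharaman and M. Sabri, Ann. Math. **189**, 753 (2019).

[14] A. S. Bandeira, M. T. Boedihardjo and R. van Handel, Invent. Math. **234**, 419 (2023), Sec. 2.1. In (20) we have used their inequality $\sigma_*\le\min(\sigma,v)$.

[15] J. A. Tropp, Found. Comput. Math. **12**, 389 (2012).
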